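# One tensor category for Yangians, quantum loop algebras and twisted quantum loop algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a complex simple Lie algebra and let $q$ not be a root of unity. We prove that the finite-dimensional representations of $Y_\hbar(\mathfrak g)$, of $U_q(L\mathfrak g)$, and of each twisted algebra $U_q(L\mathfrak g^\sigma)$ form equivalent tensor categories, for the standard coproducts. This lifts Hernandez's folding of Grothendieck rings to a monoidal equivalence in all twisted types, and shows that the tensor category does not depend on $q$. The construction generalizes the factorization of the $D_2^{(2)}$ spin chain into staggered XXZ chains.

## 1. Introduction

Let $U$ be one of the following Hopf algebras, with its standard coproduct.

- **(Y)** The Yangian $Y_\hbar(\mathfrak g)$, with $\hbar\neq0$.
- **(Q)** The quantum loop algebra $U_q(L\mathfrak g^\sigma)$. Here $q\in\mathbb C^\times$ is not a root of unity and $\sigma$ is a diagram automorphism of order $r\in\{1,2,3\}$. The case $r=1$ is the untwisted algebra.

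Let $\mathcal C(U)$ be the tensor category of finite-dimensional $U$-modules, of type 1 in case (Q). The problem is to compare these categories.

### Known results

Hernandez [H2] constructed a folding isomorphism between the Grothendieck rings of the skeletal subcategories $\mathcal C_{\mathbb Z}$ and $\mathcal C^\sigma_{\mathbb Z}$ of the untwisted and twisted algebras. It was conjectured to preserve simple classes. This was proved in type $A$ by Kang, Kashiwara, Kim and Oh [KKKO], in classical types with $r=2$ by Fujita and Qin [FQ], and in general by Neguț and Wang [NW].

These results compare characters. Neguț and Wang list the construction of a functorial relation inducing the folding as an open direction [NW, §1], in the wider setting of shifted category $\mathcal O$. Monoidal equivalences are known for the core subcategories $\mathcal C_Q$, through quiver Hecke algebras [KKKO, Na]. Those subcategories contain only finitely many fundamental modules and are not closed under duals.

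For Yangians and untwisted quantum loop algebras, Gautam and Toledano Laredo [GT2] constructed an equivalence of abelian categories, defined on a subcategory of Yangian modules. It has a *meromorphic* tensor structure, both for the Drinfeld coproducts [GT3] and for the standard ones [GTW]. Such a structure identifies tensor products after a generic spectral shift.

### New results

**Theorem A.** Let $U,U'$ be any two algebras in the list above, for the same $\mathfrak g$. There is a $\mathbb C$-linear exact monoidal equivalence
$$G:\mathcal C(U)\longrightarrow\mathcal C(U').$$
It is the identity on underlying vector spaces and linear maps. It preserves $\ell$-weight spaces when spectral parameters are identified as in §2.2.

**Corollary B.** In every twisted type, including $A_{2n}^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$, Hernandez's folding is induced by a monoidal equivalence $\mathcal C_{\mathbb Z}\simeq\mathcal C_{\mathbb Z}^\sigma$.

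Thus Ext groups and submodule lattices of arbitrary tensor products also agree. In §7 we deduce a factorization of twisted R-matrix denominators for all pairs of simple modules in $\mathcal C^\sigma_{\mathbb Z}$. We do not treat infinite-dimensional modules.

### The idea

Li, Cao, Yang, Shi and Wang [LCYSW] solve the open $D_2^{(2)}$ chain through the factorization $t(u)\propto\tilde t(u+i\pi)\,\tilde t(u)$. It rests on an earlier identity, which up to a change of basis reads
$$R(u)\propto\tilde R_{14}(u+i\pi)\,\big[\tilde R_{13}(u)\tilde R_{24}(u)\big]\,\tilde R_{23}(u-i\pi).\tag{1}$$
The bracket is the untwisted R-matrix. The two staggered factors are invertible at the points where the bracket degenerates, so near those points they act as a Drinfeld twist.

We apply this observation to Cartan currents. Near each spectral point, the currents of $U$ and $U'$ differ by an invertible factor. We split that factor into two halves, as in (1), and absorb them into the raising and lowering operators.

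Rescaling currents by Cartan series and using an abelian twist are ideas of [GT1, GT2, GT3]. The triangular operator $\Theta$ in §4 is a version of the operator that conjugates the standard coproduct to the Drinfeld coproduct [KT, GTW]. The main new step is Proposition 6, which shows that the poles of two such operators always cancel.

## 2. The algebras

### 2.1 Presentation

Let $I$ be the set of nodes of $\mathfrak g$, and let $b_{ij}=d_ic_{ij}$ be the symmetrized Cartan matrix, with coprime $d_i>0$.

In case (Q), let $S=\mathbb C^\times$, let $\omega$ be a primitive $r$-th root of unity, and put
$$\theta_c(z)=\frac{q^cz-1}{z-q^c},\qquad \zeta(z)=\frac{z+1}{2(z-1)},\qquad \partial=z\frac d{dz}.$$
In case (Y), normalize $\hbar=2$, let $S=\mathbb C$ and $r=1$, and put
$$\theta_c(z)=\frac{z+c}{z-c},\qquad\zeta(z)=\frac1z,\qquad\partial=\frac d{dz}.$$
We write the group $S$ multiplicatively in both cases. So in case (Y) the points $z/w$, $zq^c$, $ze^\tau$ and $1=\omega$ mean $z-w$, $z+c$, $z+\tau$ and $0$.

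Set $\gamma_{ij}(z)=\prod_{s\in\mathbb Z/r}\theta_{b_{i,\sigma^sj}}(\omega^{-s}z)$. Then
$$\gamma_{ij}(z)\gamma_{ji}(1/z)=1,\qquad\gamma_{ii}(1)=-1.\tag{2}$$
The first identity follows from $\theta_c(z)\theta_c(1/z)=1$. In the second, the factor $s=0$ equals $-1$. For $r=2$ the other factor is $\theta_c(-1)=1$, and for $r=3$ the other two factors cancel.

Let $I_0\subset I$ be a set of representatives of the $\sigma$-orbits. Put $n_i=r$ if $\sigma i=i$, and $n_i=1$ otherwise. Let $\mathcal A_i=\mathbb C[w^{\pm n_i}]$ in case (Q) and $\mathcal A_i=\mathbb C[w]$ in case (Y).

The Drinfeld generators, for $i\in I_0$, are elements $E_i(\varphi),F_i(\varphi)$ linear in $\varphi\in\mathcal A_i$, together with the coefficients of the Cartan series. In case (Q) these are the series $\phi_i^\pm(z)=K_i^{\pm1}+\cdots$ in $z^{\mp n_i}$. In case (Y) there is only $\phi_i^+(z)=1+\cdots$, a series in $z^{-1}$, and we put $K_i=1$. After rescaling the $F_i(\varphi)$ by constants, the following relations hold.

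- **(U1)** The coefficients of the Cartan series commute.
- **(U2)** $\phi_i^\pm(z)E_j(\varphi)\phi_i^\pm(z)^{-1}=E_j\big(\gamma_{ij}(z/w)\varphi(w)\big)$, expanded in $z^{\mp1}$. The same holds for $F_j$ with $\gamma_{ij}^{-1}$.
- **(U3)** $[E_i(\varphi),F_j(\chi)]=\delta_{ij}\oint\varphi\chi\phi_i$.

In case (Q), $\oint\varphi\phi_i$ is $n_i^{-1}$ times the constant term of $\varphi(\phi_i^+-\phi_i^-)$. In case (Y), it is the coefficient of $z^{-1}$ in $\varphi\phi_i^+$. We write $E_i=E_i(1)$ and $F_i=F_i(1)$.

### 2.2 Loop weights

Let $X$ be the quotient of $I\times S$ by $(i,a)\sim(\sigma i,\omega a)$, and write $[i,a]$ for a class. Put $X_i=\{[i,a]:a\in S\}$. This is the set of maximal ideals of $\mathcal A_i$.

Let $D$ be the free abelian group on $X$, with elements $m=\sum_ym_y\,y$. Define
$$Y_{[j,a]}=[j,aq^{-d_j}]-[j,aq^{d_j}],\qquad A_{[j,a]}=\sum_{i\in I}\big([i,aq^{-b_{ij}}]-[i,aq^{b_{ij}}]\big).$$
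The $Y_x$ form a basis of a subgroup $P\subset D$. Since $d_i$ divides $b_{ij}$, telescoping gives $A_x\in P$.

For $m\in P$ define rational functions $\psi_{i,m}$, multiplicative in $m$, by
$$\psi_{i,Y_{[j,b]}}(z)=\prod_{s:\ \sigma^sj=i}\theta_{d_i}(z/\omega^sb).$$
Directly from the definitions,
$$\partial\log\psi_{i,m}(z)=\sum_{b\in S}m_{[i,b]}\,\zeta(z/b),\qquad\psi_{i,A_{[j,b]}}(z)=\gamma_{ij}(z/b).\tag{3}$$

Define the *height* on $P$ by $\operatorname{ht}Y_{[i,a]}=\langle\varpi_i,\rho^\vee\rangle>0$, and extend it to a homomorphism $D\to\mathbb Q$. Then $\operatorname{ht}A_x=1$.

Choose representatives $\Lambda\ni1$ for $S/\langle q,\omega\rangle$. The map $(\lambda,i,p)\mapsto[i,\lambda q^p]$ is a bijection $\Lambda\times I\times\mathbb Z\to X$, and $\Lambda$ has the cardinality of the continuum. Given $U$ and $U'$, fix a bijection $\Lambda\to\Lambda'$ with $1\mapsto1$. **This identifies $X$, $D$, $P$, the $Y_x$ and the $A_x$ for the two algebras.** We use the same height for both.

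**Lemma 1.** The $A_x$ form a basis of a direct summand of $D$.

*Proof.* On each copy of $I\times\mathbb Z$, the $A_x$ are the images of the standard $\mathbb Z$-basis of $\mathbb Z[v^{\pm1}]^I$ under the matrix $(v^{-b_{ij}}-v^{b_{ij}})$. We have $|b_{ij}|<(b_{ii}+b_{jj})/2$ for $i\ne j$. So the top and bottom terms of the determinant come from the diagonal, and have coefficients $\pm1$.

Hence the matrix is injective over $\mathbb Z$ and modulo every prime, and its cokernel is finitely generated over $\mathbb Z$. The cokernel is therefore torsion-free, and so free. ∎

### 2.3 Standard facts

The proof of Theorem A uses three known facts about $U$.

**(F1) Presentation and triangular decomposition.** $U$ is defined by (U1)–(U3) and further relations, each a homogeneous polynomial in the $E$'s alone or in the $F$'s alone. Multiplication $U^+\otimes U^0\otimes U^-\to U$ is bijective, and the monomials in the Cartan generators form a basis of $U^0$. See [L] for (Y), [B, H1] for $r=1$, and [D2, Theorems 9.1 and 9.2] for $r>1$.

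**(F2) Loop weights.** On $V\in\mathcal C(U)$, each joint eigenvalue of the Cartan series is the expansion of $(\psi_{i,m})_i$ for some $m\in P$. See [Kn], [FR, Proposition 1] and [H2, Lemma 3.1]. We write $V_m$ for the generalized eigenspace.

**(F3) Coproduct.** Weights add in tensor products, and
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.$$
Grade $U$ by $\deg E=1$ and $\deg F=-1$. Then $\Delta\phi_i^+-\phi_i^+\otimes\phi_i^+$ has coefficients in $\sum_{j>0}U_{-j}\otimes U_j$. See [Kn], [FR, Lemma 1], [D1, §7.1] and [W, §3].

Damiani's papers take $q$ to be an indeterminate. We use her results for $q$ not a root of unity, as stated in [W, §§2–3].

## 3. The local form of a module

For $x=[i,a]$ with $i\in I_0$, choose a homomorphism $\kappa_x:D\to\mathbb C((\tau))^\times$ such that
$$\kappa_x(m)=\psi_{i,m}(ae^\tau)\quad(m\in P),\qquad(\log\kappa_x(y))'=\sum_{b:\,[i,b]=y}\zeta(ae^\tau/b)\quad(y\in X).$$
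To obtain one, take any solutions of the differential equations. By (3), the first condition then holds up to a character $P\to\mathbb C^\times$. This character extends to $D$ because $\mathbb C^\times$ is divisible, and we divide by the extension.

From $\zeta(e^\tau)=\tau^{-1}+O(\tau)$ and (2) we get
$$\kappa_x(y)\in\tau^{\delta_{xy}}\mathbb C[[\tau]]^\times,\qquad\kappa_x(A_y)(\tau)\,\kappa_y(A_x)(-\tau)=1,\qquad\kappa_x(A_x)(0)=-1.\tag{4}$$

A *Cartan datum* on a finite-dimensional space $V$ is a family of commuting operators $h_{y,k}$ ($y\in X$, $k\ge0$), almost all zero, such that:

- $h_{y,k}$ is nilpotent for $k\geq1$;
- $V=\bigoplus_{m\in P}V_m$, with $h_{y,0}=m_y$ on $V_m$.

We give $V_m$ the height $\operatorname{ht}m$. For a homomorphism $\mu:D\to\mathbb C((\tau))^\times$, define
$$\mu^h(\tau)\big|_{V_m}=\mu(m)(\tau)\,\exp\Big(\sum_y\sum_{k\ge1}\frac{(-1)^k}{k!}(\log\mu(y))^{(k)}(\tau)\,h_{y,k}\Big).$$
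This is multiplicative in $\mu$. Put $\Phi_x=\kappa_x^h$. By (4),
$$\text{the polar part of }\Phi_x^{-1}\Phi_x'\text{ is }\sum_{k\geq0}h_{x,k}\tau^{-k-1}.\tag{5}$$

**Definition.** A *local module* is a space with a Cartan datum and elements
$$e_x(u)=\sum_{n\geq0}e_{x,n}u^{-n-1},\qquad f_x(u)=\sum_{n\geq0}f_{x,n}u^{-n-1}$$
of $\operatorname{End}V\otimes\big(\mathbb C((u))/\mathbb C[[u]]\big)$, almost all zero, such that:

- **(L1)** $[h_{y,k},e_x(u)]=(A_x)_y\,u^ke_x(u)$ and $[h_{y,k},f_x(u)]=-(A_x)_y\,u^kf_x(u)$.
- **(L2)** $[e_{x,n},f_{y,l}]=\delta_{xy}\operatorname{Res}_u u^{n+l}\Phi_x(u)$.

Morphisms are linear maps commuting with all $h,e,f$.

By (L1), moving $e_x(u)$ to the left past $h_{y,k}$ replaces it by $h_{y,k}+(A_x)_yu^k$. Taylor's formula therefore gives
$$\begin{aligned}\mu^h(\tau)e_x(u)&=\mu(A_x)(\tau-u)\,e_x(u)\mu^h(\tau),\\ \mu^h(\tau)f_x(u)&=\mu(A_x)(\tau-u)^{-1}f_x(u)\mu^h(\tau).\end{aligned}\tag{6}$$
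Only finitely many powers of $u$ contribute here.

**Lemma 2.** On any local module, the formulas
$$E_i(\varphi)=\sum_{x=[i,a]\in X_i}\operatorname{Res}_u\varphi(ae^u)e_x(u),\qquad F_i(\varphi)=\sum_{x=[i,a]\in X_i}\operatorname{Res}_u\varphi(ae^u)f_x(u),\tag{7}$$
$$\phi_i(z)\big|_{V_m}=\psi_{i,m}(z)\exp\Big(\sum_{b\in S}\sum_{k\geq1}\frac{(-1)^k}{k!}(\partial^{k-1}\zeta)(z/b)\,h_{[i,b],k}\Big)\tag{8}$$
define operators satisfying (U1)–(U3), where $\phi_i^\pm$ are the expansions of $\phi_i$. Every $V\in\mathcal C(U)$ arises from a unique local module, compatibly with morphisms.

*Proof.* We first recover the local operators from $V\in\mathcal C(U)$.

Take logarithms in (U2) with $i=j$. In case (Y), the coefficient of $z^{-2}$ in $\log\gamma_{ii}(z/w)$ is $2b_{ii}w$. In case (Q), the coefficient of $z^{\mp n_i}$ is $\pm c\,w^{\pm n_i}$. Here $c=(q-q^{-1})(q+1+q^{-1})$ if $b_{i,\sigma i}=-1$, and $c=q^{2d_in_i}-q^{-2d_in_i}$ otherwise. In particular $c\neq0$.

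It follows that the kernels of $E_i,F_i:\mathcal A_i\to\operatorname{End}V$ are ideals. They have finite codimension, so the Chinese remainder theorem gives unique $e_x,f_x$ satisfying (7).

Take $\varphi\neq0$ with $E_i(\varphi)=0$ on $V$. By (U3), $\varphi\phi_i^+$ is a polynomial in case (Y), and $\varphi\phi_i^+=\varphi\phi_i^-$ is a Laurent polynomial in case (Q). So the Cartan series are expansions of one rational function $\phi_i$.

By (F2), $\log(\phi_i/\psi_{i,m})$ on $V_m$ is a rational function of $z^{n_i}$ with commuting nilpotent values. It vanishes at $\infty$ in case (Y), and takes opposite values at $0$ and $\infty$ in case (Q). The functions $(\partial^{k-1}\zeta)(z/b)$ form a basis of the rational functions with this boundary condition. This gives a unique Cartan datum satisfying (8). All these constructions are natural in $V$.

It remains to compare the relations, given (7) and (8). Formula (8) ensures (U1) and the required constant terms, and it gives $\phi_i(ae^\tau)=\Phi_{[i,a]}(\tau)$. By the residue theorem,
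$$\oint\varphi\phi_i=\sum_{x=[i,a]\in X_i}\operatorname{Res}_u\varphi(ae^u)\Phi_x(u).$$
Elements of $\mathcal A_i$ have arbitrary jets at finitely many points, so (U3) is equivalent to (L2).

In the same way, (U2) for $E$ is equivalent to
$$\phi_i(z)e_x(u)=\gamma_{ij}(z/ae^u)\,e_x(u)\phi_i(z)\qquad(x=[j,a]).$$
Expanded at $z=be^\tau$, this is (6) for $\mu=\kappa_{[i,b]}$. So it follows from (L1). Conversely, it implies (L1) on taking logarithmic derivatives in $\tau$ and then polar parts, by (5). The case of $F$ is identical. ∎

**Lemma 3 (rigidity).** Let $g:V\to V'$ be a linear map between local modules that changes height by $j$.

- If $j>0$ and $g$ commutes with all $F_i$, then $g=0$.
- If $j<0$ and $g$ commutes with all $E_i$, then $g=0$.

*Proof.* For each $i\in I_0$, the operators $E_i,F_i,K_i$ give a finite-dimensional representation of $\mathfrak{sl}_2$ or of $U_{q_i}(\mathfrak{sl}_2)$. Here $q_i=q^{d_in_i}$, except that $q_i=q^{1/2}$ when $b_{i,\sigma i}=-1$. The Cartan element is therefore diagonalizable.

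Let $w_i(m)$ be the sum of the coefficients in $m$ of the $Y_x$ with $x\in X_i$. Then $V_m$ has weight $w_i(m)$, or $2w_i(m)$ in the exceptional case.

We may assume that $g$ is homogeneous for all $w_i$. If $g\neq0$ commutes with $F_i$, it is a lowest weight vector in $\operatorname{Hom}(V,V')$, so it does not increase $w_i$. Height is a positive combination of the $w_i$, so $j\le0$. The second statement is symmetric. ∎

Since $F_i=\sum_{x\in X_i}f_{x,0}$, the lemma applies when $g$ commutes with all $f_{x,0}$, and similarly for the $e_{x,0}$. By taking matrix entries, it also applies to a single factor of a tensor product, and after extension of scalars.

**Proposition 4.** $\mathcal C(U)$ is isomorphic to the category of local modules.

*Proof.* Local modules are of type 1 by the proof of Lemma 3. We must check the further relations in (F1).

Let $Z$ be a polynomial of degree $n$ in the $E$'s that vanishes in $U$. We show by induction on $n$ that $Z$ acts as zero on any local module. The case $n=0$ is trivial.

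Using only (U1)–(U3), write $[Z,F_j]=\sum_\alpha Z_\alpha M_\alpha$. Here the $M_\alpha$ are distinct Cartan monomials and the $Z_\alpha$ are polynomials of degree $n-1$ in the $E$'s. By (F1), each $Z_\alpha$ vanishes in $U$, so it acts as zero by induction. Thus $Z$ commutes with all $F_j$, and it acts as zero by Lemma 3. The relations in the $F$'s are treated symmetrically. ∎

## 4. Uniqueness of triangular tensor products

A linear map $V\otimes W\to V'\otimes W'$ has *order* $j$ if it changes the height of the second factor by $j$. We write $O(>j)$ for a sum of maps of orders greater than $j$.

**Definition.** A *triangular product* on $\mathcal C(U)$ assigns to each pair $V,W$ a module structure $V*W$ on the vector space $V\otimes W$, such that tensor products of morphisms are morphisms, heights add, and
$$\begin{aligned}h_{y,k}&=h_{y,k}\otimes1+1\otimes h_{y,k}+O(>0),\\ e_{x,n}&=e_{x,n}\otimes1+O(>0),\\ f_{x,n}&=1\otimes f_{x,n}+O(>-1).\end{aligned}\tag{9}$$

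Taking the order-zero part is an algebra homomorphism on sums of operators of nonnegative order. The projectors onto the $(V*W)_m$ are polynomials in the $h_{y,0}$. So (9) implies
$$\mu^h=\mu^h\otimes\mu^h+O(>0)\quad\text{on }V*W.\tag{10}$$

For a homomorphism $\lambda:D\to\mathbb Q$, put $\lambda(h_k)=\sum_y\lambda(y)h_{y,k}$. By (L1),
$$[\lambda(h_k),e_{x,n}]=\lambda(A_x)e_{x,n+k},\qquad[\lambda(h_k),f_{x,n}]=-\lambda(A_x)f_{x,n+k}.\tag{11}$$

**Lemma 5.** The standard tensor product is triangular.

*Proof.* By (F3), heights add and $\Phi_y=\Phi_y\otimes\Phi_y+O(>0)$. The first line of (9) follows from (5).

For $x\in X_i$, Lemma 1 gives $\lambda$ with $\lambda(A_y)=\delta_{xy}$. Then $e_{x,n}=[\lambda(h_n),E_i]$ and $f_{x,n}=-[\lambda(h_n),F_i]$ on every module. Substituting $\Delta E_i$ and $\Delta F_i$ gives the other two lines. ∎

**Proposition 6.** Let $*_1,*_2$ be triangular products on $\mathcal C(U)$. There is a unique morphism $\Xi_{V,W}:V*_1W\to V*_2W$ of the form $1+O(>0)$. It is invertible and natural in $V$ and $W$.

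*Proof.*

**Step 1: a morphism $g:V*_1W\to V'*_2W'$ with $g=O(>0)$ is zero.** Take the terms of lowest order in $gf_{x,0}=f_{x,0}g$. They show that the lowest component of $g$ commutes with all $1\otimes f_{x,0}$. This component vanishes by Lemma 3.

Step 1 proves uniqueness and naturality. Invertibility is clear, so only existence remains.

**Step 2: a formal spectral shift.** Let $V^{(N)}=V\otimes\mathbb C[t]/(t^N)$, with $U$ acting through the shift
$$\phi_i(z)\mapsto\phi_i(ze^{-t}),\qquad E_i(\varphi)\mapsto E_i(\varphi(we^t)),\qquad F_i(\varphi)\mapsto F_i(\varphi(we^t)).$$
By (5) and (7), its local operators are
$$g_n(t)=\sum_l\binom nl t^{n-l}g_l\qquad(g=h_y,\ e_x,\ f_x).\tag{12}$$
Multiplication by $t$ and reduction modulo $t^{N-1}$ are morphisms. For a triangular product $*$, the modules $V^{(N)}*W$ therefore define $\mathbb C[[t]]$-linear operators $h,e,f$ on $(V\otimes W)[[t]]$. These reduce to $V*W$ at $t=0$, and they satisfy (9) and (11).

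By (L2) and (10), $[e_{x,n},f_{y,l}]$ has no component of negative order, and its order-zero part does not depend on $*$.

**Step 3: block-diagonalizing the Cartan operators.** Work over $\mathbb C((t))$. For $k\ge1$ put $H_k=\operatorname{ht}(h_k)$, and let $\bar H_k$ be its order-zero part. By (12), on operators that change the height of $V$ by $\nu$,
$$\operatorname{ad}\bar H_k=\nu t^k+\text{nilpotent}.\tag{13}$$

We look for $\Theta=1+\sum_{j>0}\Theta_j$, preserving total height, with $\Theta_j$ of order $j$ and $H_1\Theta=\Theta\bar H_1$. The equation reads
$$[\bar H_1,\Theta_j]=-\sum_{0<l\le j}(H_1)_l\,\Theta_{j-l},\qquad\Theta_0=1,$$
where $(H_1)_l$ is the component of order $l$. It can be solved recursively, by (13) with $\nu=-j$.

Replace every operator $g$ by $\Theta^{-1}g\Theta$. This preserves the leading terms in (9) and the last assertion of Step 2. The operators $h_{y,k}$ and $H_k$ now commute with $\bar H_1$, so by (13) they equal their order-zero parts. In particular, they do not depend on $*$.

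**Step 4: the conjugated $e$ and $f$ do not depend on $*$.** By (11),
$$(\operatorname{ad}\bar H_2)e_{x,n}=(\operatorname{ad}\bar H_1)^2e_{x,n},\qquad(\operatorname{ad}\bar H_2)f_{x,n}=-(\operatorname{ad}\bar H_1)^2f_{x,n}.$$
Since $\bar H_1$ and $\bar H_2$ commute, (13) shows that a nonzero component of $e_{x,n}$ has $\nu=\nu^2$. Likewise a nonzero component of $f_{x,n}$ has $\nu=-\nu^2$. So $e_{x,n}$ has only orders $0$ and $1$, and $f_{x,n}$ has only orders $-1$ and $0$.

Let $a_{x,n}$ be the difference between the conjugated $e_{x,n}$ for $*_1$ and for $*_2$. Let $b_y$ be the corresponding difference for $f_{y,0}$. By (9), $a_{x,n}$ has order $1$ and $b_y$ has order $0$. Comparing the order-zero parts of $[e_{x,n},f_{y,0}]$ gives
$$[a_{x,n},1\otimes f_{y,0}]=-[e_{x,n}(t)\otimes1,\,b_y].$$

The left side vanishes for large $n$, because $a_{x,n}=(\operatorname{ad}\bar H_1)^na_{x,0}$ and $a_{x,0}$ has $\nu=0$. By (12), the right side is $t^n$ times a polynomial in $n$. Hence both sides vanish for all $n$.

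So $a_{x,n}$ raises the height of $W$ and commutes with all $1\otimes f_{y,0}$. Also $b_y$ lowers the height of $V$ and commutes with all $e_{x,0}\otimes1$. Both are zero by Lemma 3. The remaining $f_{y,l}$ agree by (11).

**Step 5: cancellation of poles.** Let $\Theta^{(1)},\Theta^{(2)}$ be the operators of Step 3 for $*_1,*_2$. By Steps 3 and 4,
$$\Xi(t)=\Theta^{(2)}(\Theta^{(1)})^{-1}=1+O(>0)$$
intertwines the two original families of operators. Both families are regular at $t=0$.

If $\Xi(t)$ had a pole, its most singular coefficient would be a nonzero morphism $V*_1W\to V*_2W$ of the form $O(>0)$. This contradicts Step 1. So we may take $\Xi_{V,W}=\Xi(0)$. ∎

## 5. Factorization and the functor

Let $\kappa,\kappa'$ be the homomorphisms of §3 for $U,U'$. By (4), the ratio $\rho_x=\kappa'_x/\kappa_x$ takes values in $\mathbb C[[\tau]]^\times$, and
$$\rho_x(A_y)(\tau)\,\rho_y(A_x)(-\tau)=1,\qquad\rho_x(A_x)(0)=1.\tag{14}$$

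For example, let $U=U_q(L\mathfrak g)$ and $U'=U_q(L\mathfrak g^\sigma)$, and let $m\in P$ be supported on $I\times q^{\mathbb Z}$. Then
$$\psi'_{i,m}(z)=\psi_{i,m}(z)\prod_{s\neq0}\psi_{\sigma^si,m}(\omega^sz).\tag{15}$$
This is the analogue of $t(u)\propto\tilde t(u)\tilde t(u+i\pi)$. At the points $x=[i,q^p]$, the ratio $\rho_x(m)$ is the expansion of the product of the staggered factors.

**Lemma 7.** There is a bimultiplicative map $B:D\times D\to\mathbb C[[\tau]]^\times$ with
$$\rho_x(m)(\tau)=\frac{B(A_x,m)(\tau)}{B(m,A_x)(-\tau)},\qquad B(A_x,A_x)(0)=1.$$

*Proof.* By Lemma 1, $D=\big(\bigoplus_x\mathbb ZA_x\big)\oplus D'$ for some subgroup $D'$. Order $X$ totally. For $m\in D'$, put $B(m,\cdot)=1$ and $B(A_x,m)=\rho_x(m)$. Put
$$B(A_x,A_y)=\begin{cases}\rho_x(A_y)&x<y,\\ \rho_x(A_x)^{1/2}&x=y,\\ 1&x>y,\end{cases}$$
taking the square root with constant term $1$. The required identity is immediate for $m\in D'$, and follows from (14) for $m=A_y$. ∎

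Put
$$\mu_x^+(m)(\tau)=B(A_x,m)(\tau),\qquad\mu_x^-(m)(\tau)=B(m,A_x)(-\tau)^{-1},\qquad g_x^\pm=(\mu_x^\pm)^h.$$
The $g_x^\pm$ are invertible power series, and $(\kappa'_x)^h=g_x^+g_x^-\Phi_x$.

For a local module $V$ of $U$, let $GV$ be the same space, with the same Cartan datum and with
$$\tilde e_x(u)=g_x^+(u)e_x(u),\qquad\tilde f_x(u)=g_x^-(u)f_x(u).$$

**Proposition 8.** $G$ is an isomorphism of categories $\mathcal C(U)\to\mathcal C(U')$.

*Proof.* Relation (L1) is unchanged. By (6),
$$\begin{aligned}e_x(u)g_y^-(v)&=B(A_x,A_y)(u-v)\,g_y^-(v)e_x(u),\\ f_y(v)g_x^+(u)&=B(A_x,A_y)(u-v)\,g_x^+(u)f_y(v).\end{aligned}$$
The two scalar factors agree, so
$$[\tilde e_x(u),\tilde f_y(v)]=B(A_x,A_y)(u-v)\,g_x^+(u)g_y^-(v)\,[e_x(u),f_y(v)].$$
Relation (L2) says that for every $p\in(\operatorname{End}V)[[u,v]]$,
$$\operatorname{Res}_u\operatorname{Res}_v\,p(u,v)[e_x(u),f_y(v)]=\delta_{xy}\operatorname{Res}_u\,p(u,u)\Phi_x(u).$$
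Since $B(A_x,A_x)(0)=1$, we obtain
$$[\tilde e_{x,n},\tilde f_{y,l}]=\delta_{xy}\operatorname{Res}_u\,u^{n+l}g_x^+(u)g_x^-(u)\Phi_x(u).$$
This is (L2) for $U'$. The construction preserves morphisms, and $B^{-1}$ gives its inverse. Now apply Proposition 4 to $U$ and to $U'$. ∎

## 6. The monoidal structure

### The tensor isomorphism

Define an invertible operator $\mathcal B_{V,W}$, natural in $V$ and $W$, whose restriction to $V_m\otimes W_{m'}$ is
$$B(m,m')(0)\,\exp\Big(\sum_{y,y'}\ \sum_{k+l\ge1}\frac{(-1)^l}{k!\,l!}\big(\log B(y,y')\big)^{(k+l)}(0)\;h_{y,k}\otimes h_{y',l}\Big).$$
It preserves both heights and commutes with all $h\otimes1$ and $1\otimes h$. As in (6), Taylor's formula gives
$$\begin{aligned}\mathcal B\,(\tilde e_x(u)\otimes1)&=(\tilde e_x(u)\otimes g_x^+(u))\,\mathcal B,\\ \mathcal B\,(1\otimes\tilde f_x(u))&=(g_x^-(u)\otimes\tilde f_x(u))\,\mathcal B.\end{aligned}\tag{16}$$
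By Lemma 5 and (10), the raising and lowering operators of $G(V\otimes W)$ are
$$\tilde e_x(u)\otimes g_x^+(u)+O(>0),\qquad g_x^-(u)\otimes\tilde f_x(u)+O(>-1).$$

Define $GV*GW$ by replacing each operator $g$ of $G(V\otimes W)$ with $\mathcal B^{-1}g\mathcal B$. By (16), $*$ is a triangular product on $\mathcal C(U')$. Proposition 6 compares it with the standard product. We obtain natural isomorphisms
$$J_{V,W}=\mathcal B_{V,W}\,\Xi_{GV,GW}:\ GV\otimes GW\longrightarrow G(V\otimes W),\qquad J=\mathcal B+O(>0).\tag{17}$$

The functor $G$ fixes the trivial module. If $V$ or $W$ is trivial, then $\mathcal B=1$. In that case no nonzero operator of positive order preserves total height, so $J=1$. This proves the unit axiom.

### Associativity

Let $M=GV_1\otimes GV_2\otimes GV_3$. We must show that the two isomorphisms
$$\alpha=J_{V_1\otimes V_2,V_3}(J_{V_1,V_2}\otimes1),\qquad\beta=J_{V_1,V_2\otimes V_3}(1\otimes J_{V_2,V_3})$$
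from $M$ to $G(V_1\otimes V_2\otimes V_3)$ are equal.

Say that an operator has *bidegree* $(a,c)$ if it lowers the height of $V_1$ by $a$ and raises the height of $V_3$ by $c$. Both $\alpha$ and $\beta$ preserve total height. By (17) and the first line of (9):

- every component of $\alpha$ has $c>0$, or has $c=0$ and $a\geq0$;
- every component of $\beta$ has $a>0$, or has $a=0$ and $c\geq0$;
- both have $(0,0)$-component $\mathcal B_{12}\mathcal B_{13}\mathcal B_{23}$, because $B$ is bimultiplicative and the exponent in $\mathcal B$ is bilinear in $h$.

Consequently $\alpha-\beta$ has no component with both $a\le0$ and $c\le0$.

Suppose that $g=\beta^{-1}(\alpha-\beta)\in\operatorname{End}_{U'}M$ is nonzero. Order bidegrees lexicographically, comparing $a$ first. Let $g_0$ be the lowest component of $g$, of bidegree $(a,c)$. The lowest component of $\beta$ is invertible and has bidegree $(0,0)$. So $\alpha-\beta=\beta g$ has a nonzero component of bidegree $(a,c)$.

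Apply (9) twice to $M=GV_1\otimes(GV_2\otimes GV_3)$. The lowest components of $\tilde e_{x,0}$ and $\tilde f_{x,0}$ on $M$ are $\tilde e_{x,0}\otimes1\otimes1$ and $1\otimes1\otimes\tilde f_{x,0}$. Hence $g_0$ commutes with all of these operators.

Lemma 3 on the first factor gives $a\le0$, and on the third factor it gives $c\le0$. This is a contradiction. So $\alpha=\beta$, and **Theorem A is proved**. ∎

*Proof of Corollary B.* The skeletal subcategories consist of the modules whose $\ell$-weights lie in the span of the $Y_{[i,q^p]}$. Since $(GV)_m=V_m$, the functor $G$ restricts to an equivalence between them. Its effect on $\ell$-weights is (15), which is Hernandez's folding. ∎

Let $L(m)$ and $L'(m)$ be the simple modules of highest $\ell$-weight $m$ over $U$ and $U'$. The highest $\ell$-weight of a simple module is its unique $\ell$-weight of maximal height. Hence $GL(m)\cong L'(m)$. This recovers the finite-dimensional character theorem of [NW], which we have not used.

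## 7. Factorization of R-matrices

Let $V(z)$ denote the spectral shift of $V$. For simple $V$ and $W$, the intertwiners $V(z)\otimes W\to W\otimes V(z)$ over $\mathbb C(z)$ form a one-dimensional space. It is spanned by the normalized R-matrix $R_{V,W}(z)$, which exchanges the highest weight vectors (see [Ka, §9] and [GTW]).

**Corollary C.** For simple $V,W\in\mathcal C(U)$, there are matrices $J_1(t),J_2(t)$, invertible over $\mathbb C[[t]]$, with
$$R_{GV,GW}(e^t)=J_2(t)^{-1}\,R_{V,W}(e^t)\,J_1(t).\tag{18}$$

*Proof.* By (12) and Taylor's formula, the series $g_x^\pm(u)$, $e_x(u)$ and $f_x(u)$ on $V^{(N)}$ are those of $V$ evaluated at $u-t$. Thus $G(V^{(N)})=(GV)^{(N)}$. By naturality, $J_{V^{(N)},W}$ and $J_{W,V^{(N)}}$ have limits $J_1(t)$ and $J_2(t)$ that are invertible over $\mathbb C[[t]]$.

For large $p$, the map $t^pR_{V,W}(e^t)$ is a morphism modulo every $t^N$. Applying $G$ shows that the right side of (18) is a $U'$-intertwiner. Both $J_1$ and $J_2$ act by units of $\mathbb C[[t]]$ on the line of maximal height. Rescaling $J_1$ by a unit gives the correct normalization. ∎

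Equation (18) is a local form of (1), valid for all types and all simple modules. It has a global consequence.

Let $m,n$ be highest $\ell$-weights supported on $I\times q^{\mathbb Z}$. Let $\operatorname{den}_{m,n}(z)$ be the monic polynomial whose zeros, with multiplicity, are the poles in $\mathbb C^\times$ of $R_{L(m),L(n)}(z)$ for $U_q(L\mathfrak g)$. Define $\operatorname{den}^\sigma_{m,n}(z)$ in the same way for $U_q(L\mathfrak g^\sigma)$. Let $\sigma$ act on $m$ through $I$.

**Corollary D.** Up to a nonzero constant,
$$\operatorname{den}^\sigma_{m,n}(z)=\prod_{s=0}^{r-1}\operatorname{den}_{\sigma^sm,\,n}(\omega^sz).$$

*Proof.* We first show that all poles lie in $\langle q,\omega\rangle$. For the untwisted algebra this group is $q^{\mathbb Z}$.

Let $c$ and $c'$ lie outside this group. Apply Theorem A with $U'=U$, choosing $c\in\Lambda$, $c'\in\Lambda'$ and a bijection with $c\mapsto c'$. By (18), the pole orders at $c$ and $c'$ are equal. There are only finitely many poles, so this common order is zero.

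Now let $c=\omega^{-s}q^p$. For the twisted algebra we have $[i,ac]=[\sigma^si,aq^p]$, so
$$L'(m)(c)\cong G\big(L(\sigma^sm)(q^p)\big).$$
By (18), the order of $\operatorname{den}^\sigma_{m,n}$ at $c$ equals the order of $\operatorname{den}_{\sigma^sm,n}$ at $q^p=\omega^sc$. By the first part of the proof, the other factors of the product do not vanish at $c$. ∎

For example, the vector representation of $D_{n+1}^{(1)}$ has denominator $(z-q^2)(z-q^{2n})$. Corollary D gives $(z^2-q^4)(z^2-q^{4n})$ for $D_{n+1}^{(2)}$, in agreement with the computation for fundamental modules in [O].
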